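\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Open Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vT}{\mathbf{T}}
\newcommand{\vX}{\mathbf{X}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

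\begin{document}

\title[Values of $G$-functions at $S$-units]{On the linear independence of values of $G$-functions at $S$-units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following a programme of C.~L.~Siegel, it has been proved by A.~I.~Galochkin (1974), E.~Bombieri (1981) and D.~V.~and G.~V.~Chudnovsky (1985) that linearly independent $G$-functions take linearly independent values at rational points whose denominator exceeds a sufficiently high power of the numerator. This condition fails along many geometric progressions and leaves open, for example, the irrationality of $\Li_2((2/3)^n)$ for large $n$. Here we combine the methods of Siegel and Roth and show that for $S$-units $b$ of large height $H(b)$ it is enough to assume $|b|\le H(b)^{-\delta}$ with any fixed $\delta>0$. In particular, a $G$-function which is not a rational function is irrational at all sufficiently high powers of any non-zero algebraic number in the open unit disc. We also treat values at several points whose heights need not be comparable.
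\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A power series
$$
f(z)=\sum_{n=0}^\infty a_nz^n
$$
over a number field is called a {\it $G$-function\/} if it satisfies a non-trivial homogeneous linear differential equation with polynomial coefficients, and if the conjugates of $a_0,\ldots,a_n$, as well as the least common denominator of these numbers, grow at most exponentially with $n$. This class, introduced by Siegel~\cite{Sie}, is closed under sums, products and differentiation. It contains the algebraic power series and the {\it polylogarithms\/}
$$
\Li_s(z)=\sum_{n=1}^\infty \frac{z^n}{n^s},\qquad s=1,2,\ldots\,.
$$

Linearly independent $G$-functions are expected to have linearly independent values at algebraic points, unless a relation is forced by geometry. For instance, $1,\Li_1(\alpha),\ldots,\Li_s(\alpha)$ are believed to be linearly independent over $\Q$ for every rational $\alpha$ with $0<|\alpha|<1$.

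The general results in this direction are due to Galochkin~\cite{Gal}, Bombieri~\cite{Bom} and Chudnovsky and Chudnovsky~\cite{CC}, see also~\cite{And,FR1}. In their simplest form they say that for $G$-functions $f_1,\ldots,f_N\in\Q[[z]]$, linearly independent over $\Q(z)$, there is a constant $c>1$ such that the values at a rational point $p/q\ne0$ are linearly independent over $\Q$ whenever
\begin{equation}\label{eq:classical}
q>(2|p|)^{c}.
\end{equation}
For polylogarithms, explicit approximations lead to better conditions of the same shape, see~\cite{DHK,Hata,Nik,RV}. At arbitrary algebraic points of the disc of convergence, Fischler and Rivoal~\cite{FR2} have bounded from below the dimension of the space spanned by a long family of values, but this does not apply to a prescribed value.

In general the exponent in~\eqref{eq:classical} cannot be taken close to $1$, since
\begin{equation}\label{eq:example}
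\sqrt{1+\frac{2n+1}{n^2}}\in\Q,\qquad n=1,2,\ldots\,.
\end{equation}
On the other hand, if $q\le |p|^c$ then no power of $p/q$ satisfies~\eqref{eq:classical}, however close to the origin it may be. Thus the following basic case of the above expectation is out of reach of these results.

\begin{question}\label{q:main}
Let $f\in\Q[[z]]$ be a $G$-function which is not a rational function and let $\alpha\in\Q$ with $0<|\alpha|<1$. Is $f(\alpha^n)$ irrational for all sufficiently large $n$?
\end{question}

For algebraic $f$ a positive answer follows from Siegel's theorem on integral points, see also D\`ebes~\cite{Deb}. Furthermore, Corvaja and Zannier~\cite{CZ1,CZ2} have used the Subspace Theorem to study the values of quite general power series at $S$-units. Their method requires the logarithmic height of the value to be at most a constant multiple of that of the argument and, in several variables, the heights of the coordinates to be comparable. For a transcendental function, however, nothing bounds the height of a hypothetical rational value. To our knowledge, Question~\ref{q:main} has been open already for $f=\Li_2$ and $\alpha=2/3$.

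Here we answer Question~\ref{q:main} in the affirmative. In fact we obtain linear independence for any number of $G$-functions, over any number field and at any place, without either of these restrictions on heights. Our argument has three ingredients:
\begin{itemize}
\item[(i)] the conversion of a numerical relation into a functional one by means of the differential equation, followed by the passage to a determinant, as in the method of Siegel~\cite{Sie} and Bombieri~\cite{Bom};
\item[(ii)] a second moment argument involving many hypothetical exceptions at once, as in the work of Roth~\cite{Roth} and Ridout~\cite{Rid}, which we organise in terms of weighted bases as Faltings and W\"ustholz~\cite{FW} do;
\item[(iii)] the Product Theorem of Faltings~\cite{Fal}, in the form due to Evertse~\cite{Ev2}.
\end{itemize}
Auxiliary functions in many variables and concentration of measure have also been applied to $G$-functions, in a different way, by Calegari, Dimitrov and Tang~\cite{CDT}.

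The reason that we need no bound on the coefficients of a relation is that they enter our auxiliary function only linearly, while its degrees are sent to infinity after all the points have been chosen.

\subsection{Main results}

Let $K$ be a number field of degree $d$ over $\Q$. For a place $w$ of $K$ we let $|\cdot|_w$ extend the usual or the $p$-adic absolute value of $\Q$, we write $K_w$ for the completion, and we put $d_w=[K_w:\Q_w]/d$. We fix a place $v$ and a finite set of places $S$ which contains $v$ and all the Archimedean places. For $x\in K^*$ we define
$$
h(x)=\sum_w d_w\log\max\{1,|x|_w\},\qquad h_S(x)=\sum_{w\notin S}d_w\bigl|\log|x|_w\bigr|.
$$
Thus $h(x)=\log H(x)$ is the Weil logarithmic height, and $h_S(x)=0$ exactly when $x$ is an {\it $S$-unit}.

We start with the values at one point.

\begin{theorem}\label{thm:one}
Let $f_1,\ldots,f_N\in K[[z]]$ be $G$-functions which are linearly independent over $K(z)$, and let $\delta>0$. There is $\eps>0$ such that for every $b\in K^*$ with
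\begin{equation}\label{eq:cond}
h(b)\ge 1/\eps,\qquad h_S(b)\le\eps h(b),\qquad \log|b|_v\le-\delta h(b),
\end{equation}
the series $f_1,\ldots,f_N$ converge at $b$ in $K_v$ and their values are linearly independent over $K$.
\end{theorem}

In particular, the conclusion holds for all but finitely many $S$-units $b$ with $|b|_v\le H(b)^{-\delta}$. We see from~\eqref{eq:example} that the second condition in~\eqref{eq:cond} cannot be omitted. Taking $b=\alpha^n$, we settle Question~\ref{q:main}.

\begin{cor}\label{cor:powers}
Let $K\subseteq\C$, let $f\in K[[z]]$ be a $G$-function and let $\alpha\in K$ with $0<|\alpha|<1$.
\begin{enumerate}
\item If $f\notin K(z)$, then $f(\alpha^n)\notin K$ for all sufficiently large $n$.
\item If $f$ is transcendental over $K(z)$ and $D\ge1$ is fixed, then for all sufficiently large $n$ the value $f(\alpha^n)$ is not an algebraic number of degree at most $D$.
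\end{enumerate}
\end{cor}

Next we consider several points, with no assumption on the relative size of their heights.

\begin{theorem}\label{thm:many}
Let $f_1,\ldots,f_N$ and $\delta$ be as in Theorem~\ref{thm:one} and let $k\ge1$. There is $\eps>0$ with the following property. Assume that each of $b_1,\ldots,b_k\in K^*$ satisfies~\eqref{eq:cond} and that
\begin{equation}\label{eq:indep}
h\left(b_1^{e_1}\cdots b_k^{e_k}\right)\ge\delta\max\{h(b_j):~e_j\ne0\}
\end{equation}
for all non-zero $(e_1,\ldots,e_k)\in\Z^k$ with $\max_j|e_j|\le1/\eps$. Then the $N^k$ products
\begin{equation}\label{eq:products}
f_{i_1}(b_1)\cdots f_{i_k}(b_k),\qquad 1\le i_1,\ldots,i_k\le N,
\end{equation}
are linearly independent over $K$.
\end{theorem}

Some condition such as~\eqref{eq:indep} is necessary because of identities like $\Li_2(z^2)=2\Li_2(z)+2\Li_2(-z)$. It holds for powers of multiplicatively independent numbers, which gives the following result.

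\begin{cor}\label{cor:alg}
Let $K\subseteq\C$ and let $f_1,\ldots,f_r\in K[[z]]$ be $G$-functions which are algebraically independent over $K(z)$. Let $\alpha_1,\ldots,\alpha_k\in K^*$ be multiplicatively independent and of absolute value less than $1$. For every $D\ge1$ there is $n_0$ such that for all $n_1,\ldots,n_k\ge n_0$ the $rk$ numbers
$$
f_i\left(\alpha_j^{n_j}\right),\qquad 1\le i\le r,\ 1\le j\le k,
$$
satisfy no non-trivial polynomial relation over $K$ of degree at most $D$.
\end{cor}

The polylogarithms are algebraically independent over $\C(z)$, see, for example,~\cite{MPH}. Hence, for any fixed $s$, the numbers
$$
1,\qquad \Li_i\left((2/3)^m\right),\qquad \Li_i\left((4/5)^n\right),\qquad i=1,\ldots,s,
$$
are linearly independent over $\Q$ as soon as $\min\{m,n\}$ is large enough.

Finally, applying Theorem~\ref{thm:many} to $\sqrt{1+z}$, we obtain a result on square products of the kind studied by Walsh~\cite{Wal}.

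\begin{cor}\label{cor:squares}
Let $a_1,\ldots,a_k\ge2$ be multiplicatively independent integers. For any choice of signs, there are only finitely many $k$-tuples of positive integers $n_1,\ldots,n_k$ for which $(a_1^{n_1}\pm1)\cdots(a_k^{n_k}\pm1)$ is a square.
\end{cor}

Corollary~\ref{cor:squares} is only a by-product. It concerns algebraic functions and so belongs to the domain of the $abc$ and Vojta conjectures, on which OpenAI has recently announced results, see~\cite[Section~1.2]{JH}. We make no use of these. We also note that, as usual with the method of Roth, our proofs do not allow one to compute $\eps$ or $n_0$.

\section{Preliminaries}

\subsection{Notation and conventions}

Both $U=O(V)$ and $U\ll V$ mean that $|U|\le cV$ for a constant $c$ which may depend on $K$, $S$, $v$, $\delta$, $k$ and $f_1,\ldots,f_N$, but never on $\eps$ or on the points at which the functions are evaluated. Since decreasing $\delta$ weakens our hypotheses, we assume that $\delta\le1$.

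The height of a finite family $\cA$ of elements of $K$ is
$$
h(\cA)=\sum_w d_w\log\max\left(\{1\}\cup\{|a|_w:~a\in\cA\}\right).
$$
The height of a polynomial, or of a collection of vectors or matrices, is the height of the family of all its coefficients. As $1/d\le d_w\le1$, we have $\log|a|_w\le d\,h(\cA)$ for all $a\in\cA$ and all $w$. We also use that $h(1/x)=h(x)$, $h_S(x)\le2h(x)$ and $h_S(xy)\le h_S(x)+h_S(y)$.

We put $\N=\{0,1,\ldots\}$. For a multi-index $\kappa$ we denote by $|\kappa|$ the sum of its entries, by $\partial^\kappa$ the corresponding partial derivative, and by $U[\kappa]$ the corresponding coefficient of a power series $U$.

We repeatedly use the following fact: given $K$-linearly independent families of power series in pairwise disjoint sets of variables, the products with one factor from each family are $K$-linearly independent.

\subsection{Differential systems}

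The functions $f_1,\ldots,f_N$ and all their derivatives span a finite-dimensional space over $K(z)$. We may complete $f_1,\ldots,f_N$ to a basis of this space by adding some of the derivatives, as this only strengthens Theorems~\ref{thm:one} and~\ref{thm:many}. Hence we assume that the column vector $Y=(f_1,\ldots,f_N)^t$ satisfies
$$
Y'=AY
$$
with an $N\times N$ matrix $A$ over $K(z)$. Let $\Delta\in K[z]$ be a common denominator of the entries of $A$. We have $Y^{(j)}=A_jY$, where
$$
A_0=I,\qquad A_{j+1}=A_j'+A_jA,
$$
and the entries of $\Delta^jA_j$ are polynomials of degree $O(j)$.

We need the theorem of Chudnovsky and Chudnovsky~\cite{CC} that a system which has a solution consisting of $K(z)$-linearly independent $G$-functions satisfies the Galochkin condition, see also~\cite[Chapter~VI]{And} and~\cite[Chapter~VIII]{DGS}. We state it as follows.

\begin{lemma}\label{lem:Chud}
For $s\ge1$, the collection of polynomial matrices $\Delta^jA_j/j!$, $0\le j\le s$, has height $O(s)$.
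\end{lemma}

The quoted theorem bounds the contribution of the finite places. The Archimedean places contribute $O(s)$ because the matrices $C_j=\Delta^jA_j$ satisfy $C_{j+1}=\Delta C_j'-j\Delta'C_j+C_j\Delta A$.

We now put $B=(\operatorname{tr}A)I-A^t$.

\begin{lemma}\label{lem:Phi}
Let $b\in K$ lie in the open disc of $v$-adic convergence of $Y$, with $h(b)\ge1$ and $\Delta(b)\ne0$. There are an $N\times N$ matrix $\Phi_b$ over $K[[T]]$ and a series $\psi_b\in K[[T]]$ such that
$$
\Phi_b(0)=I,\qquad \Phi_b'=B(b+T)\Phi_b,\qquad \Phi_b^t\,Y(b+T)=\psi_b\,Y(b),
$$
and
$$
h\left(\Phi_b[0],\ldots,\Phi_b[s]\right)\ll s\,h(b),\qquad s\ge0.
$$
\end{lemma}

\begin{proof}
The matrix
$$
\Psi(T)=\sum_{j=0}^\infty\frac{A_j(b)}{j!}T^j
$$
satisfies $\Psi(0)=I$ and $\Psi'=A(b+T)\Psi$, and the Taylor formula gives $Y(b+T)=\Psi Y(b)$ over $K_v[[T]]$. We take
$$
\psi_b=\det\Psi,\qquad \Phi_b=\psi_b\left(\Psi^{-1}\right)^t.
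$$
Since $\psi_b'=\psi_b\operatorname{tr}A(b+T)$, the three identities follow.

The height bound is trivial for $s=0$. For $s\ge1$, evaluating the matrices of Lemma~\ref{lem:Chud} at $b$ and dividing by $\Delta(b)^j$, we see that $\Psi[0],\ldots,\Psi[s]$ together have height $O(s\,h(b))$. The entries of $\Phi_b$ are the cofactors of $\Psi$. So each of their coefficients of order at most $s$ is a signed sum of at most $N!(s+1)^N$ products of $N-1$ entries of $\Psi[0],\ldots,\Psi[s]$, and the bound follows.
\end{proof}

\subsection{Linear equations and Wronskians}

We use Siegel's lemma in the following form, see~\cite[Section~2.9]{BG}.

\begin{lemma}\label{lem:Siegel}
A system of at most $U/2$ homogeneous linear equations in $U$ unknowns, whose coefficients form a family $\cA$ of elements of $K$, has a non-zero solution in $K^U$ of height $O(h(\cA)+\log(2U))$.
\end{lemma}

We also recall the criterion for linear independence in terms of generalised Wronskians, which is proved for power series in~\cite{BD}.

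\begin{lemma}\label{lem:Wronsk}
Let $G_1,\ldots,G_\rho$ be $K$-linearly independent power series over $K$ in several variables. There are multi-indices $\kappa_1,\ldots,\kappa_\rho$ with $|\kappa_i|<\rho$ such that
$$
\det\left(\partial^{\kappa_i}G_j\right)_{i,j=1}^\rho\ne0.
$$
\end{lemma}

\subsection{Zeros of high multiplicity and vanishing sums}

The next statement is a form of the arithmetic Product Theorem~\cite{Fal}.

\begin{lemma}\label{lem:product}
For $M\ge2$ and $0<\sigma\le1$ there is a constant $C\ge1$, depending only on $M$, $\sigma$ and $k$, with the following property. Let $F$ be a non-zero polynomial over $K$ in $M$ blocks of at most $k$ variables each, of degree at most $D_i$ in the $i$th block, where $D_1,\ldots,D_M$ are positive integers with $D_i\ge CD_{i+1}$. Assume that all derivatives $\partial^{(\kappa_1,\ldots,\kappa_M)}F$ with
$$
\sum_{i=1}^M\frac{|\kappa_i|}{D_i}<\sigma
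$$
vanish at a $K$-rational point $(\xi_1,\ldots,\xi_M)$. Then for some $i$ there is a non-zero polynomial $P$ over $K$ in the $i$th block of variables such that
$$
P(\xi_i)=0,\qquad \deg P\le C,\qquad D_i\,h(P)\le C\left(D_1+h(F)\right).
$$
\end{lemma}

\begin{proof}
In this proof, ``bounded'' refers to $M$, $\sigma$ and $k$ only. We homogenise $F$ to multidegree $(D_1,\ldots,D_M)$. By the corollary to Theorems~1 and~2 of Evertse~\cite{Ev2}, the point lies in a product $Z_1\times\cdots\times Z_M$ of projective varieties, at least one of which, say $Z_i$, is not the whole projective space. Moreover, these varieties have bounded degrees and are defined over an extension $K_1/K$ of bounded degree, and their (non-negative) heights are such that $\sum_j D_jh(Z_j)$ is at most a bounded multiple of $D_1+\cdots+D_M+h(F)$.

The Chow form of $Z_i$ provides a non-zero form over $K_1$ of degree $\deg Z_i$ which vanishes on $Z_i$ and whose projective height is at most a bounded multiple of $h(Z_i)+1$. We obtain $P$ by taking the norm of this form to $K$, dehomogenising, and scaling so that one coefficient equals $1$.
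\end{proof}

To exclude such polynomials $P$ we use another result of Evertse~\cite{Ev1}.

\begin{lemma}\label{lem:units}
Let $r\ge1$. There is no infinite sequence of relations
$$
x_0+\cdots+x_r=0,\qquad x_0,\ldots,x_r\in K^*,
$$
without vanishing proper subsums, along which $h(x_1/x_0)\to\infty$ and $h_S(x_i)=o(h(x_1/x_0))$ for $i=0,\ldots,r$.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1]{Ev1}, the relations without vanishing proper subsums in $S$-integers $x_i$ which satisfy
\begin{equation}\label{eq:admissible}
\sum_{i=0}^r\sum_{w\in S}d_w\log|x_i|_w\le\frac12h(x_0:\cdots:x_r)
\end{equation}
give only finitely many projective points $(x_0:\cdots:x_r)$. Here the height on the right is the projective height, which is at least $h(x_1/x_0)$.

Given a sequence as in the statement, we make all $x_i$ into $S$-integers by multiplying them by a positive integer $q$ with $\log q\le d\sum_ih_S(x_i)$. This preserves the hypotheses. By the product formula, the left hand side of~\eqref{eq:admissible} is at most $\sum_ih_S(x_i)$. So~\eqref{eq:admissible} eventually holds, which contradicts $h(x_1/x_0)\to\infty$.
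\end{proof}

\section{Auxiliary polynomials at exceptional points}

\subsection{From numerical to functional relations}
\label{sec:rel}

We call a point $\vb=(b_1,\ldots,b_k)$ {\it $\eps$-exceptional\/} if each $b_j$ satisfies~\eqref{eq:cond} and the products~\eqref{eq:products} are linearly dependent over $K$. We always assume that $\eps$ is small enough in terms of the data on which our implied constants depend. Since $G$-functions have a positive radius of convergence at every place, Lemma~\ref{lem:Phi} then applies to each $b_j$.

Let $\vb$ be $\eps$-exceptional. We use the variables $\vT=(T_1,\ldots,T_k)$ and $\vX=\vb+\vT$, and we put
$$
\Phi_{\vb}=\Phi_{b_1}(T_1)\otimes\cdots\otimes\Phi_{b_k}(T_k).
$$
The entries $\varphi_\ell(\vX)$, $1\le\ell\le N^k$, of $Y(X_1)\otimes\cdots\otimes Y(X_k)$ are linearly independent over $K(\vX)$. By assumption there is a non-zero column vector $\lambda$ over $K$ with $\sum_\ell\lambda_\ell\varphi_\ell(\vb)=0$. Let $u_\ell\in K[[\vT]]$ be the entries of the non-zero vector $\Phi_{\vb}\lambda$. By Lemma~\ref{lem:Phi}, in $K_v[[\vT]]$ we have
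$$
\sum_\ell\varphi_\ell(\vb+\vT)u_\ell(\vT)=\prod_{j=1}^k\psi_{b_j}(T_j)\sum_\ell\lambda_\ell\varphi_\ell(\vb)=0.
$$

Let $u_\ell$, $\ell\in\cL$, be a maximal subfamily which is linearly independent over $K(\vX)=K(\vT)$. There are polynomials $p\ne0$ and $p_{i,\ell}$ in $K[\vX]$ with $pu_i=\sum_{\ell\in\cL}p_{i,\ell}u_\ell$ for $i\notin\cL$. Hence
\begin{equation}\label{eq:relation}
\sum_{\ell\in\cL}g_\ell(\vb+\vT)u_\ell(\vT)=0,
\end{equation}
where the series
$$
g_\ell=p\varphi_\ell+\sum_{i\notin\cL}p_{i,\ell}\varphi_i\in K[[\vX]],\qquad \ell\in\cL,
$$
are non-zero. Below, $g_\ell[\ve]$ refers to the expansion in powers of $\vX$, while for all other series the brackets refer to the expansion in powers of $\vT$.

\subsection{Set-up of parameters}
\label{sec:par}

For $\ve\in\N^k$ we define
$$
\|\ve\|=\sum_{j=1}^ke_jh(b_j),\qquad \omega(\ve)=-\log|\vb^{\ve}|_v.
$$
By~\eqref{eq:cond},
\begin{equation}\label{eq:weights}
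|\ve|\le\eps\|\ve\|,\qquad \delta\|\ve\|\le\omega(\ve)\le d\|\ve\|.
\end{equation}

Let $W$ be a real parameter. It is always chosen last, and is sufficiently large in terms of $\eps$, the points under consideration and the data attached to them in Section~\ref{sec:rel}. In particular, $\log W$ and every quantity which depends only on these data, such as $h(\lambda)$, are $O(\eps W)$. We put
$$
\cE=\left\{\ve\in\N^k:~e_j\le W/h(b_j),\ j=1,\ldots,k\right\},
$$
and we let $V\subseteq K[[\vT]]$ be the vector space over $K$ with the basis
$$
\cM=\left\{\vX^{\ve}u_\ell:~\ve\in\cE,\ \ell\in\cL\right\}.
$$

By Lemma~\ref{lem:Phi}, for every $\kappa\in\N^k$ we have
\begin{equation}\label{eq:height u}
h\left(u_\ell[\kappa']:~\ell\in\cL,\ \kappa'\le\kappa\right)\ll\|\kappa\|+\eps W,
\end{equation}
where $\kappa'\le\kappa$ is meant coordinatewise. Since
\begin{equation}\label{eq:binomial}
\left(\vX^{\ve}u_\ell\right)[\kappa]=\sum_{\kappa'\le\kappa}\binom{\ve}{\kappa'}\vb^{\ve-\kappa'}u_\ell[\kappa-\kappa'],
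\end{equation}
for all $\ve,\kappa\in\N^k$, $\ell\in\cL$ and $w\in S$ we obtain
\begin{equation}\label{eq:monomial}
\log\left|\left(\vX^{\ve}u_\ell\right)[\kappa]\right|_w\le\log|\vb^{\ve}|_w+|\ve|\log2+O\left(\|\kappa\|+\eps W\right).
\end{equation}
For $\ve\in\cE$ we have $|\ve|\le k\eps W$, so the middle term can then be dropped.

\subsection{A second basis}

The relation~\eqref{eq:relation} provides another basis of $V$, whose elements are on average smaller at $v$ than those of $\cM$.

\begin{lemma}\label{lem:basis}
Let
$$
\gamma=\frac{\delta}{3N^k}\left(\frac{\delta}{6kd}\right)^k.
$$
There are a basis $\cB$ of $V$ and weights $\omega(\zeta)\in[0,kdW]$, $\zeta\in\cB$, such that:
\begin{enumerate}
\item the mean of $\omega(\zeta)$ over $\cB$ exceeds the mean of $\omega(\ve)$ over $\cE$ by at least $\gamma W$;
\item the matrix which expresses $\cB$ in terms of $\cM$ has height $O(\eps W)$;
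\item for all $\zeta\in\cB$ and $\kappa\in\N^k$ we have
$$
\log|\zeta[\kappa]|_v\le-\omega(\zeta)+O\left(\|\kappa\|+\eps W\right).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\ve_0,\ell_0)$ be the lexicographically least pair with $g_{\ell_0}[\ve_0]\ne0$. It does not depend on $W$, so we may assume that $\omega(\ve_0)\le\delta W/3$. For each $\ve\in\N^k$ with $\omega(\ve)\le\delta W/3$ we put
$$
\zeta_{\ve}=\sum_{\ell\in\cL}\ \sum_{\substack{\vr\ge\ve\\ \omega(\vr)\le\delta W}}g_\ell[\vr-\ve]\,\vX^{\vr}u_\ell.
$$
By~\eqref{eq:weights}, all $\vr$ in this sum belong to $\cE$, so $\zeta_{\ve}\in V$. The lexicographically least term of $\zeta_{\ve}$ is a non-zero multiple of $\vX^{\ve+\ve_0}u_{\ell_0}$. Hence replacing $\vX^{\ve+\ve_0}u_{\ell_0}$ with $\zeta_{\ve}$, for all these $\ve$, is an invertible triangular transformation of $\cM$. Let $\cB$ be the resulting basis. We give each $\zeta_{\ve}$ the weight $\delta W$, and each remaining element $\vX^{\vr}u_\ell$ the weight $\omega(\vr)$.

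As $\omega(\ve+\ve_0)\le2\delta W/3$, each replacement increases the total weight by at least $\delta W/3$. By~\eqref{eq:weights}, a replacement is made whenever $e_j\le\delta W/(3kd\,h(b_j))$ for all $j$. So there are at least $(\delta/(6kd))^k\#\cE$ replacements. Since $\#\cB\le N^k\#\cE$, we obtain~(1).

By the definition of a $G$-function, the coefficients of $f_1,\ldots,f_N$ of order at most $s$ have height $O(s+1)$. Hence the family $g_\ell[\vr]$, $\ell\in\cL$, $\vr\in\cE$, has height $O(\eps W)$, which is~(2). For the same reason,
$$
|g_\ell[\vr]|_v\le c^{|\vr|}\exp(O(\eps W)),\qquad \vr\in\N^k,
$$
with a constant $c\ge1$ depending only on $K$ and $Y$.

For the elements of $\cM$ which have been kept, (3) follows from~\eqref{eq:monomial}. For the others, multiplying~\eqref{eq:relation} by $\vX^{\ve}$ we obtain
$$
\zeta_{\ve}[\kappa]=-\sum_{\ell\in\cL}\ \sum_{\substack{\vr\ge\ve\\ \omega(\vr)>\delta W}}g_\ell[\vr-\ve]\left(\vX^{\vr}u_\ell\right)[\kappa],
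$$
where the series converges in $K_v$. Thus, by~\eqref{eq:monomial},
$$
|\zeta_{\ve}[\kappa]|_v\le\exp\left(O\left(\|\kappa\|+\eps W\right)\right)\sum_{\omega(\vr)>\delta W}(2c)^{|\vr|}\exp(-\omega(\vr)).
$$
Let $\vartheta=\eps\delta^{-1}\log(4c)$, which we may assume to be less than $1$. By~\eqref{eq:weights} we have $(4c)^{|\vr|}\le\exp(\vartheta\omega(\vr))$. So the last sum is at most
$$
\exp\left(-(1-\vartheta)\delta W\right)\sum_{\vr\in\N^k}2^{-|\vr|}=\exp\left(-\delta W+O(\eps W)\right),
$$
which proves~(3).
\end{proof}

\subsection{The second moment argument}

We now take $m$ points
$$
\vb_\mu=(b_{\mu,1},\ldots,b_{\mu,k}),\qquad \mu=1,\ldots,m,
$$
all of them $\eps$-exceptional. We carry out the above construction for each of them, with the same $W$ and with disjoint sets of variables $\vX_\mu=\vb_\mu+\vT_\mu$, and we mark the resulting objects with the subscript $\mu$. Multiplication embeds
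$$
V_*=V_1\otimes\cdots\otimes V_m
$$
in $K[[\vT_1,\ldots,\vT_m]]$. This space has two bases, $\cM_*$ and $\cB_*$, formed by the products of elements of the $\cM_\mu$ and of the $\cB_\mu$, respectively. For $\kappa\in\N^{km}$ we write
$$
\|\kappa\|=\sum_{\mu=1}^m\sum_{j=1}^k\kappa_{\mu,j}h(b_{\mu,j}).
$$

\begin{lemma}\label{lem:G}
There are $m\ge2$ and $\eps_0>0$, depending only on $K$, $S$, $v$, $\delta$, $k$ and $Y$, with the following property. For $\eps\le\eps_0$, any $\eps$-exceptional points $\vb_1,\ldots,\vb_m$ and all sufficiently large $W$, there is a non-zero $G\in V_*$ whose coordinates in the basis $\cM_*$ have height $O(\eps mW)$ and such that
$$
G[\kappa]=0\qquad\text{whenever}\quad\|\kappa\|\le W.
$$
\end{lemma}

\begin{proof}
All implied constants in this proof are independent of $m$.

To an element $\prod_\mu\vX_\mu^{\ve_\mu}u_{\mu,\ell_\mu}$ of $\cM_*$ and a place $w\in S$ we attach the sum
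\begin{equation}\label{eq:sum w}
\sum_{\mu=1}^m\log\left|\vb_\mu^{\ve_\mu}\right|_w,
\end{equation}
and we let $\beta_w$ be its mean over $\cM_*$. By the product formula and~\eqref{eq:cond},
\begin{equation}\label{eq:beta}
\sum_{w\in S}d_w\beta_w\le\sum_{\mu,j}\frac{W}{h(b_{\mu,j})}h_S(b_{\mu,j})\le k\eps mW.
\end{equation}
To an element $\zeta_1\cdots\zeta_m$ of $\cB_*$ we attach the weight $\sum_\mu\omega_\mu(\zeta_\mu)$. By Lemma~\ref{lem:basis}~(1), its mean is at least $-\beta_v+\gamma mW$.

We put
$$
\eta=\frac{\gamma}{2d\,\#S}.
$$
We call an element of $\cM_*$ {\it typical\/} if for every $w\in S$ the sum~\eqref{eq:sum w} is at most $\beta_w+\eta mW$. We call an element of $\cB_*$ {\it heavy\/} if its weight is at least $-\beta_v+(\gamma-\eta)mW$.

For a uniformly chosen basis element, each of the above sums consists of $m$ independent terms of size $O(W)$ and so has variance $O(mW^2)$. By the Chebyshev inequality, the proportions of non-typical elements in $\cM_*$ and of non-heavy elements in $\cB_*$ are $O(1/m)$. We take $m$ so large that both are at most $1/4$.

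We look for a linear combination $G$ of heavy elements whose coordinates at all non-typical elements of $\cM_*$ vanish. This is a linear system with at least three times as many unknowns as equations. Its coefficients have height $O(\eps mW)$ by Lemma~\ref{lem:basis}~(2), and also $\log\dim V_*\ll\eps mW$. By Lemma~\ref{lem:Siegel} there is such a $G\ne0$ whose coordinates in $\cB_*$, and hence also in $\cM_*$, have height $O(\eps mW)$.

Suppose that $G[\kappa]\ne0$ for some $\kappa$ with $\|\kappa\|\le W$. Expanding $G$ in the basis $\cM_*$ and using~\eqref{eq:monomial}, for $w\in S\setminus\{v\}$ we derive
$$
\log|G[\kappa]|_w\le\beta_w+\eta mW+O(W+\eps mW).
$$
Expanding $G$ in the basis $\cB_*$ and using Lemma~\ref{lem:basis}~(3), we derive
$$
\log|G[\kappa]|_v\le\beta_v-\gamma mW+\eta mW+O(W+\eps mW).
$$
For $w\notin S$ we use the basis $\cM_*$ again, together with~\eqref{eq:binomial} and the ultrametric inequality. The powers of the $b_{\mu,j}$ contribute a factor of at most
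$$
\prod_{\mu,j}\max\left\{1,|b_{\mu,j}|_w\right\}^{W/h(b_{\mu,j})}.
$$
Hence, by~\eqref{eq:cond} and~\eqref{eq:height u},
$$
\sum_{w\notin S}d_w\log|G[\kappa]|_w\le O(W+\eps mW).
$$
Substituting these bounds in the product formula for $G[\kappa]$ and recalling~\eqref{eq:beta}, we obtain
\begin{align*}
0&\le-d_v\gamma mW+\eta mW\#S+O(W+\eps mW)\\
&\le\left(-\frac{\gamma}{2d}+O\left(\frac1m+\eps\right)\right)mW.
\end{align*}
This is impossible if $m$ is large enough and $\eps$ is small enough.
\end{proof}

\subsection{Passing to a polynomial}

From now on $m$ is fixed as in Lemma~\ref{lem:G}, so it can be absorbed in the implied constants. We put $R=N^{km}$.

\begin{lemma}\label{lem:F}
Under the conditions of Lemma~\ref{lem:G}, there is a non-zero polynomial $F\in K[\vX_1,\ldots,\vX_m]$ with
$$
\deg_{X_{\mu,j}}F\le\frac{2RW}{h(b_{\mu,j})},\qquad h(F)\ll\eps W,
$$
such that $\partial^\kappa F(\vb_1,\ldots,\vb_m)=0$ whenever $\|\kappa\|\le W/2$.
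\end{lemma}

\begin{proof}
Let $\Phi=\Phi_{\vb_1}\otimes\cdots\otimes\Phi_{\vb_m}$. This is an $R\times R$ matrix of power series which equals the identity at the origin. By construction,
$$
G=\mathbf{a}\,\Phi\,(\lambda_1\otimes\cdots\otimes\lambda_m),
$$
where $\mathbf{a}$ is a row vector of polynomials, of height $O(\eps W)$ and of degree at most $W/h(b_{\mu,j})$ in $X_{\mu,j}$.

By Lemma~\ref{lem:Phi}, the derivative of $\Phi$ with respect to $X_{\mu,j}$ is
$$
\left(I\otimes\cdots\otimes B(X_{\mu,j})\otimes\cdots\otimes I\right)\Phi.
$$
Hence $\partial^\kappa(\mathbf{a}\Phi)=\mathbf{a}_\kappa\Phi$ for some row vectors $\mathbf{a}_\kappa$ of rational functions. Let $Q=\prod_{\mu,j}\Delta(X_{\mu,j})^R$. For $|\kappa|<R$, the Leibniz rule shows that $Q\mathbf{a}_\kappa$ is a vector of polynomials, of height $O(\eps W)$ and of degree at most $W/h(b_{\mu,j})+O(1)$ in $X_{\mu,j}$.

The non-zero series $G$ lies in the span over $K$ of the entries of $\mathbf{a}\Phi$. We choose a basis $G_1=G,G_2,\ldots,G_\rho$ of this span. Then $\rho\le R$ and
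$$
\mathbf{a}\Phi=(G_1,\ldots,G_\rho)\,\Lambda
$$
with a $\rho\times R$ matrix $\Lambda$ over $K$ of rank $\rho$. Let $\Omega=(\partial^{\kappa_i}G_j)$ be the non-singular matrix given by Lemma~\ref{lem:Wronsk}. The matrix with the rows $Q\mathbf{a}_{\kappa_1},\ldots,Q\mathbf{a}_{\kappa_\rho}$ is equal to
$$
Q\,\Omega\,\Lambda\,\Phi^{-1}.
$$
The matrix $\Lambda\Phi^{-1}$ consists of power series and equals $\Lambda$ at the origin, so it has a non-zero minor of order $\rho$. Let $F$ be the corresponding minor of $Q\Omega\Lambda\Phi^{-1}$. Then $F$ is a non-zero polynomial, and the above bounds for $Q\mathbf{a}_\kappa$ give the required bounds for its degrees and height.

Finally, $F$ is divisible by $\det\Omega$ in $K[[\vT_1,\ldots,\vT_m]]$. Expanding $\det\Omega$ along the first column, we see that $F$ lies in the ideal generated by the series $\partial^{\kappa_i}G$. By Lemma~\ref{lem:G}, we therefore have $F[\kappa]=0$ whenever
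$$
\|\kappa\|\le W-R\max_{\mu,j}h(b_{\mu,j}),
$$
and for large $W$ this range includes $\|\kappa\|\le W/2$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:many}}

Suppose that the theorem is false. Then for every large integer $n$ there is a $(1/n)$-exceptional point $\vb(n)$ which satisfies~\eqref{eq:indep} for $\max_j|e_j|\le n$.

We restrict $n$ to a subsequence along which all the ratios of heights of coordinates of $\vb(n)$ have limits in $[0,\infty]$. This splits $\{1,\ldots,k\}$ into blocks $J_1,\ldots,J_s$ of coordinates of comparable height. More precisely, putting
$$
L_t(n)=\max_{j\in J_t}h(b_j(n)),\qquad t=1,\ldots,s,
$$
we may assume that $L_{t+1}(n)/L_t(n)\to\infty$ for $t<s$ and that, for some fixed $c_0\in(0,1]$,
\begin{equation}\label{eq:blocks}
h(b_j(n))\ge c_0L_t(n),\qquad j\in J_t.
\end{equation}

We set
$$
M=ms,\qquad c_1=\frac{2kR}{c_0},\qquad \sigma=\frac1{4c_1},
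$$
and we let $C$ be the corresponding constant of Lemma~\ref{lem:product}.

Let $\eps\le\eps_0$ be arbitrary. We choose $n_1<\cdots<n_m$ in our subsequence, with $n_1\ge1/\eps$, such that each of the $M$ numbers
$$
L_1(n_1),\ldots,L_s(n_1),\ \ldots,\ L_1(n_m),\ldots,L_s(n_m)
$$
after the first is at least $2C$ times the previous one. We denote these numbers by $H_1,\ldots,H_M$, and we group the $km$ variables into $M$ blocks accordingly.

The points $\vb_\mu=\vb(n_\mu)$ are $\eps$-exceptional. We take a large $W$ and the polynomial $F$ of Lemma~\ref{lem:F}. By~\eqref{eq:blocks}, its degree in the $i$th block is at most
$$
D_i=\left\lceil c_1W/H_i\right\rceil\le2c_1W/H_i,
$$
and we have $D_i\ge CD_{i+1}$. Furthermore, if $\kappa=(\kappa_1,\ldots,\kappa_M)$ satisfies $\sum_i|\kappa_i|/D_i<\sigma$, then
$$
\|\kappa\|\le\sum_{i=1}^M|\kappa_i|H_i\le2c_1W\sum_{i=1}^M\frac{|\kappa_i|}{D_i}<\frac W2,
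$$
so $\partial^\kappa F(\vb_1,\ldots,\vb_m)=0$. Hence Lemma~\ref{lem:product} gives an index $i$ and a non-zero polynomial $P$ of degree at most $C$ which vanishes at the $i$th block of coordinates. Since $H_1\ge1/\eps$, we have $D_1\le2c_1\eps W$, and thus
$$
h(P)\le\frac{C(D_1+h(F))}{D_i}\le c_2\eps H_i,
$$
where $c_2$ does not depend on $\eps$.

Letting $\eps\to0$, we find a fixed $t$ and, for infinitely many $n$, non-zero polynomials $P_n$ over $K$ with
$$
P_n\left((b_j(n))_{j\in J_t}\right)=0,\qquad \deg P_n\le C,\qquad h(P_n)=o(L_t(n)).
$$
We write the first equality as a sum of non-zero terms, one for each monomial of $P_n$, and extract a minimal vanishing subsum
$$
x_0+\cdots+x_r=0,\qquad r\ge1.
$$
Passing to a further subsequence, we may assume that the monomials which occur in this subsum do not depend on $n$. As $\vb(n)$ is $(1/n)$-exceptional, we have
$$
h_S(x_i)\le2h(P_n)+CL_t(n)/n=o(L_t(n)),\qquad i=0,\ldots,r.
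$$
On the other hand, for $n\ge C$ we see from~\eqref{eq:indep} and~\eqref{eq:blocks} that
$$
h(x_1/x_0)\ge\delta c_0L_t(n)-2h(P_n)=(\delta c_0+o(1))L_t(n).
$$
Since $L_t(n)\ge n$, this contradicts Lemma~\ref{lem:units}. \qed

\subsection{Proof of Theorem~\ref{thm:one}}

We have $h(b^e)=|e|h(b)$ and $\delta\le1$. So for $k=1$ the condition~\eqref{eq:indep} always holds, and Theorem~\ref{thm:many} applies. \qed

\begin{remark}
For $k=1$ every block consists of one variable, and the polynomial of Lemma~\ref{lem:F} already contradicts the classical lemma of Roth, see~\cite[Section~6.3]{BG}. Thus Lemmas~\ref{lem:product} and~\ref{lem:units} are essential only for $k\ge2$.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:powers}}

Let $v$ be the place given by the inclusion $K\subseteq\C$, and choose $S$ so that $\alpha$ is an $S$-unit. Since $0<|\alpha|<1$, we have $h(\alpha)>0$. For any fixed $\eps$, the numbers $b=\alpha^n$ satisfy~\eqref{eq:cond} with $\delta=-\log|\alpha|/h(\alpha)$ once $n$ is large. It remains to apply Theorem~\ref{thm:one} to $1,f$ in the first case and to $1,f,\ldots,f^D$ in the second. \qed

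\subsection{Proof of Corollary~\ref{cor:alg}}
\label{sec:alg}

We take $v$ as above and choose $S$ so that $\alpha_1,\ldots,\alpha_k$ are $S$-units. By the Dirichlet $S$-unit theorem, the vectors $(\log|\alpha_j|_w)_{w\in S}$, $j=1,\ldots,k$, are linearly independent over $\R$. Hence there is $c>0$ such that
$$
h\left(\alpha_1^{t_1}\cdots\alpha_k^{t_k}\right)=\frac12\sum_{w\in S}d_w\Bigl|\sum_{j=1}^kt_j\log|\alpha_j|_w\Bigr|\ge c\max_j|t_j|
$$
for all integers $t_1,\ldots,t_k$. So there is $\delta>0$, independent of $n_1,\ldots,n_k$, for which the numbers $b_j=\alpha_j^{n_j}$ satisfy~\eqref{eq:indep} for all non-zero integer vectors, and also satisfy~\eqref{eq:cond} once $\min_jn_j$ is large enough in terms of $\eps$.

The monomials of degree at most $D$ in $f_1,\ldots,f_r$ are $G$-functions which are linearly independent over $K(z)$, and we apply Theorem~\ref{thm:many} to them. Distinct monomials of degree at most $D$ in the numbers $f_i(b_j)$ correspond to distinct products~\eqref{eq:products}, so they are linearly independent over $K$. \qed

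\subsection{Proof of Corollary~\ref{cor:squares}}

Suppose that there are infinitely many such $k$-tuples. Passing to a subsequence and renumbering, we may assume that $n_1,\ldots,n_r\to\infty$ for some $r\ge1$, while the other exponents are constant. Let $K\subseteq\R$ be generated by the square roots of $a_1,\ldots,a_r$ and of the constant factors $a_j^{n_j}\pm1$, $j>r$. With $b_j=\pm a_j^{-n_j}$ we then have
$$
\sqrt{1+b_1}\cdots\sqrt{1+b_r}\in K.
$$
The signs do not affect absolute values, so, as in Section~\ref{sec:alg}, the numbers $b_1,\ldots,b_r$ eventually satisfy the conditions of Theorem~\ref{thm:many}. Applying it to the functions $1$ and $\sqrt{1+z}$, we obtain a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{And} Y.~Andr\'e, {\it $G$-functions and geometry\/}, Aspects of Math., vol.~E13, Vieweg, Braunschweig, 1989.

\bibitem{Bom} E.~Bombieri, `On $G$-functions', {\it Recent progress in analytic number theory, Vol.~2\/}, Academic Press, London, 1981, 1--67.

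\bibitem{BG} E.~Bombieri and W.~Gubler, {\it Heights in Diophantine geometry\/}, Cambridge Univ. Press, Cambridge, 2006.

\bibitem{BD} A.~Bostan and P.~Dumas, `Wronskians and linear independence', {\it Amer. Math. Monthly\/}, {\bf 117} (2010), 722--727.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, `The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$', {\it Preprint\/}, 2024, arXiv:2408.15403.

\bibitem{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, `Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions', {\it Lecture Notes in Math.\/}, vol.~1135, Springer, Berlin, 1985, 9--51.

\bibitem{CZ1} P.~Corvaja and U.~Zannier, `Some new applications of the Subspace Theorem', {\it Compos. Math.\/}, {\bf 131} (2002), 319--340.

\bibitem{CZ2} P.~Corvaja and U.~Zannier, `$S$-unit points on analytic hypersurfaces', {\it Ann. Sci. \'Ecole Norm. Sup.\/}, {\bf 38} (2005), 76--92.

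\bibitem{DHK} S.~David, N.~Hirata-Kohno and M.~Kawashima, `Can polylogarithms at algebraic points be linearly independent?', {\it Mosc. J. Comb. Number Theory\/}, {\bf 9} (2020), 389--406.

\bibitem{Deb} P.~D\`ebes, `On the irreducibility of the polynomials $P(t^m,Y)$', {\it J. Number Theory\/}, {\bf 42} (1992), 141--157.

\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~J.~Sullivan, {\it An introduction to $G$-functions\/}, Ann. of Math. Studies, vol.~133, Princeton Univ. Press, Princeton, 1994.

\bibitem{Ev1} J.-H.~Evertse, `On sums of $S$-units and linear recurrences', {\it Compos. Math.\/}, {\bf 53} (1984), 225--244.

\bibitem{Ev2} J.-H.~Evertse, `An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma', {\it Acta Arith.\/}, {\bf 73} (1995), 215--248.

\bibitem{Fal} G.~Faltings, `Diophantine approximation on abelian varieties', {\it Ann. of Math.\/}, {\bf 133} (1991), 549--576.

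\bibitem{FW} G.~Faltings and G.~W\"ustholz, `Diophantine approximations on projective spaces', {\it Invent. Math.\/}, {\bf 116} (1994), 109--138.

\bibitem{FR1} S.~Fischler and T.~Rivoal, `Rational approximation to values of $G$-functions, and their expansions in integer bases', {\it Manuscripta Math.\/}, {\bf 155} (2018), 579--595.

\bibitem{FR2} S.~Fischler and T.~Rivoal, `Linear independence of values of $G$-functions', {\it J. Eur. Math. Soc.\/}, {\bf 22} (2020), 1531--1576.

\bibitem{Gal} A.~I.~Galochkin, `Estimates from below of polynomials in the values of analytic functions of a certain class', {\it Math. USSR Sbornik\/}, {\bf 24} (1974), 385--407.

\bibitem{Hata} M.~Hata, `On the linear independence of the values of polylogarithmic functions', {\it J. Math. Pures Appl.\/}, {\bf 69} (1990), 133--173.

\bibitem{MPH} Hoang Ngoc Minh, M.~Petitot and J.~van der Hoeven, `Shuffle algebra and polylogarithms', {\it Discrete Math.\/}, {\bf 225} (2000), 217--230.

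\bibitem{JH} W.~Jian and K.~He, `Decidability of the Skolem problem for integer linear recurrence sequences', {\it Preprint\/}, 2026, arXiv:2612.20482.

\bibitem{Nik} E.~M.~Nikishin, `On irrationality of the values of the functions $F(x,s)$', {\it Math. USSR Sbornik\/}, {\bf 37} (1980), 381--388.

\bibitem{RV} G.~Rhin and C.~Viola, `The permutation group method for the dilogarithm', {\it Ann. Sc. Norm. Super. Pisa Cl. Sci.\/}, {\bf 4} (2005), 389--437.

\bibitem{Rid} D.~Ridout, `Rational approximations to algebraic numbers', {\it Mathematika\/}, {\bf 4} (1957), 125--131.

\bibitem{Roth} K.~F.~Roth, `Rational approximations to algebraic numbers', {\it Mathematika\/}, {\bf 2} (1955), 1--20.

\bibitem{Sie} C.~L.~Siegel, `\"Uber einige Anwendungen diophantischer Approximationen', {\it Abh. Preuss. Akad. Wiss., Phys.-Math. Kl.\/}, 1929, no.~1.

\bibitem{Wal} P.~G.~Walsh, `On Diophantine equations of the form $(x^n-1)(y^m-1)=z^2$', {\it Tatra Mt. Math. Publ.\/}, {\bf 20} (2000), 87--89.

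\end{thebibliography}

\end{document}
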